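\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Knapsack}{\mathsf{Knapsack}}
\newcommand{\MinKnapsack}{\mathsf{MinKnapsack}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator*{\avg}{avg}

\title{Fully Polynomial Semidefinite Relaxations for Knapsack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how large a relaxation of the $\Knapsack$ polytope must be in order
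to have integrality gap $1+\epsilon$ for all objective functions at once.
The best known constructions, linear or semidefinite, have size
$n^{O(1/\epsilon)}$. First, we give an explicit semidefinite relaxation of
size polynomial in both $n$ and $1/\epsilon$. This answers the semidefinite
version of a question of Van Vyve and Wolsey. Second, we give a linear
relaxation of size $(n/\epsilon)^{O(\log n)}$. Both bounds also hold for
minimum knapsack. The main tool is a decomposition theorem: a moment matrix of
polynomial size yields a probability distribution on an exponentially long
interval of integers, whose tail probabilities are almost linear in the moments.
\end{abstract}

\section{Introduction}

$\Knapsack$ can be approximated within $1+\epsilon$ in time polynomial in the
input length and $1/\epsilon$~\cite{IK,Law}. Linear programming (LP) and
semidefinite programming (SDP) relaxations have not matched this performance.
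The algorithm begins by rounding the values of the objects. A relaxation of
the $\Knapsack$ polytope is written down from the sizes and the capacity alone,
and has to work for every choice of values. It cannot simply round the sizes
instead, because feasibility may depend on their last digits.

Karlin, Mathieu and Nguyen~\cite{KMN} proved that level $t$ of the Lasserre
hierarchy has integrality gap at most $t/(t-1)$. This gives gap $1+\epsilon$
with an SDP of size $n^{O(1/\epsilon)}$. Bienstock~\cite{Bie} had obtained an
LP of comparable size from disjunctions. For $\epsilon=1/n$, neither bound is
better than listing all feasible solutions. A sharper analysis of the hierarchy
would not help, since $\Omega(1/\epsilon)$ levels are necessary
(Section~\ref{sec:lower}).

Is the exponential dependence on $1/\epsilon$ a property of the polytope, or
only of these constructions? We prove the following.

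\begin{itemize}
\item Every $\Knapsack$ polytope has an SDP relaxation of size
$(n/\epsilon)^{O(1)}$ with integrality gap at most $1+\epsilon$. It can be
written down in polynomial time.

Thus the gap $t/(t-1)$ of~\cite{KMN} is attained with size $(nt)^{O(1)}$ in
place of $n^{O(t)}$.

\item Every $\Knapsack$ polytope has an LP relaxation of size
$(n/\epsilon)^{O(\log n)}$ with integrality gap at most $1+\epsilon$.

This improves on $n^{O(1/\epsilon)}$ when $1/\epsilon$ grows faster than
$\log n$. We do not determine whether LPs of size $(n/\epsilon)^{O(1)}$ exist.

\item Both statements hold for the covering version, $\MinKnapsack$.

Here the result is new already for fixed $\epsilon$. The closest earlier bound
we know for a relaxation independent of the objective is gap $2+\epsilon$ with
size $\epsilon^{-O(1)}n^{O(\log n)}$~\cite{BFHS}.
\end{itemize}

All three follow from Theorem~\ref{thm:main}. We start from the dynamic program
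whose state is the total size selected so far, an integer with $m$ bits. Its
flow formulation stores a distribution on $2^m$ states at each step. We store
only polynomially many Fourier coefficients of this distribution, and require
some moment matrices formed from them to be positive semidefinite. The
coefficients have high degree, and they are chosen so that the probability of
exceeding any threshold can be read off consistently, up to a small error. This
is enough because, whatever the objective, the value function of the dynamic
program is monotone in the state.

\subsection{Related Work}

The question whether $\Knapsack$ has approximate linear formulations of size
polynomial in $n$ and $1/\epsilon$ goes back to Van Vyve and Wolsey~\cite{VW};
see also~\cite{Bie,FS}. Faenza and Sanit\`a~\cite{FS} showed that additional
variables are needed even for fixed $\epsilon$. The Sherali--Adams hierarchy
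keeps a gap close to $2$ for linearly many levels~\cite{KMN}, while the
semidefinite Lov\'asz--Schrijver hierarchy reaches $1+\epsilon$ after
$\epsilon^{-O(1)}$ rounds~\cite{CFG}. Some error has to be allowed. Pokutta and
Van Vyve~\cite{PV} proved a $2^{\Omega(\sqrt n)}$ lower bound for exact linear
formulations, and their reduction together with~\cite{LRS} excludes exact
semidefinite formulations of polynomial size.

For $\MinKnapsack$, the exponentially many knapsack cover inequalities give gap
$2$~\cite{CFLP}, and Bazzi, Fiorini, Huang and Svensson~\cite{BFHS} approximate
them in quasi-polynomial size. Bienstock and McClosky~\cite{BM} reach
$1+\epsilon$ with a formulation that depends on the objective.

Several of our ingredients come from elsewhere. Flow formulations of dynamic
programs are classical~\cite{MRC}. Sums of squares with a prescribed sparse
Fourier support were studied by Fawzi, Saunderson and Parrilo~\cite{FSP}, and
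Mastrolilli~\cite{Mas} used small spaces of high-degree polynomials to
strengthen $0/1$ relaxations. Comparing integers by hashing their prefixes is
standard in communication complexity~\cite{Nis}. Our hash functions form a
small-bias set in the sense of Naor and Naor~\cite{NN}, who also used expander
walks~\cite{AKS} for amplification. Alternating tensor products with distance
amplification appears in Meir's locally testable codes~\cite{Mei}. What we need
in addition is a sparse sum-of-squares proof that the bias is small. Our linear
construction uses multilinear extensions, and is close in spirit to the
quasi-polynomial LPs that Kalai, Raz and Regev~\cite{KRR} obtain from
no-signaling proofs. Finally, the plan of decomposing a feasible moment vector
is that of~\cite{KMN}, although our decomposition is a different one.

\section{Preliminaries}

\subsection{The $\Knapsack$ problem}

There are $n\ge2$ objects with nonnegative rational sizes $c_1,\dots,c_n$, and
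a rational capacity $C\ge0$. The $\Knapsack$ polytope and its optimum for a
vector of values $v\in\R^n$ are
\[
P=\mathrm{conv}\{x\in\{0,1\}^n : c\cdot x\le C\},\qquad
\OPT(v)=\max_{x\in P}v\cdot x .
\]
An \emph{LP (SDP) relaxation} of $P$ is a set $Q\supseteq P$ that is a
projection of the feasible region of a linear (semidefinite) program. Its
\emph{size} is the total number of variables, linear constraints and entries of
semidefinite matrices. The set $Q$ is not allowed to depend on $v$. It has
integrality gap at most $1+\epsilon$ if $v\cdot x\le(1+\epsilon)\OPT(v)$ for all
$v$ and all $x\in Q$, that is, if $Q\subseteq(1+\epsilon)P$.

\begin{lemma}[Frank and Tardos~\cite{FT}]\label{lem:FT}
Given $w\in\mathbb{Q}^d$ and a positive integer $N$, one can find in polynomial
time a vector $\bar w\in\mathbb{Z}^d$ with
$\|\bar w\|_\infty\le2^{4d^3}N^{d(d+2)}$ such that $w\cdot b$ and
$\bar w\cdot b$ have the same sign for all $b\in\mathbb{Z}^d$ with
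$\|b\|_1\le N-1$.
\end{lemma}

Applying this to $w=(c,C)$ with $N=n+2$ does not change $P$. From
Section~\ref{sec:decomp} on, we therefore assume that $c_1,\dots,c_n,C$ are
integers in $[0,2^m)$, where $2\le m=O(n^3)$.

\subsection{Sparse moment matrices}

We work with real functions on $\F_2^m$. The unit vectors are $e_1,\dots,e_m$.
We write $\oplus$ for the addition of points, and $\one[\cdot]$ for an
indicator. A coordinate $z_j$ in a real expression stands for the number $0$
or $1$. For $\alpha\in\F_2^m$ let $\chi_\alpha(z)=(-1)^{\alpha\cdot z}$. Every
function has a unique expansion $f=\sum_\alpha\hat f(\alpha)\chi_\alpha$, and
its \emph{spectrum} is $\{\alpha:\hat f(\alpha)\ne0\}$. For
$\Lambda,W\subseteq\F_2^m$ let
$\Lambda+W=\{\alpha+\beta:\alpha\in\Lambda,\ \beta\in W\}$.

\begin{definition}[frame]
A \emph{frame} $\cF$ is a nonempty family of subsets of $\F_2^m$, each
containing $0$. Its size is $\size(\cF)=\sum_{\Lambda\in\cF}|\Lambda|$. It is
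\emph{linear} if all its members are subspaces. It \emph{certifies} $f$ if
$f=\sum_ig_i^2$, where the spectrum of each $g_i$ is contained in some member
of $\cF$.
\end{definition}

\begin{definition}[moment cone]
Let $\Gamma=\bigcup_{\Lambda\in\cF}(\Lambda+\Lambda)$. The cone $\cK(\cF)$
consists of the vectors $y\in\R^\Gamma$ such that
\[
M_\Lambda(y):=(y_{\alpha+\beta})_{\alpha,\beta\in\Lambda}\succeq0
\qquad\text{for all }\Lambda\in\cF .
\]
If the spectrum of $f$ is contained in $\Gamma$, we put
$y(f)=\sum_\alpha\hat f(\alpha)y_\alpha$.
\end{definition}

For every point $b$, the vector $\chi(b)=(\chi_\alpha(b))_{\alpha\in\Gamma}$
lies in $\cK(\cF)$. We define \emph{translation} by $s\in\F_2^m$ through
$(\tau_sy)_\alpha=\chi_\alpha(s)y_\alpha$. Then $\tau_s\chi(b)=\chi(b\oplus s)$
and $(\tau_sy)(f)=y(f(\cdot\oplus s))$.

If $\Lambda$ is a subspace, its $|\Lambda|$ characters form an eigenbasis of
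$M_\Lambda(y)$, with eigenvalues
$\sum_{\alpha\in\Lambda}\chi_\alpha(z)y_\alpha$. So for a linear frame,
$\cK(\cF)$ is given by $\size(\cF)$ linear inequalities.

\begin{lemma}\label{lem:rules}
Suppose that $\cF$ certifies $f$.
\begin{enumerate}
\item We have $y(f)\ge0$ for all $y\in\cK(\cF)$.
\item If $\cF'$ certifies $f'$, then $\cF\cup\cF'$ certifies every nonnegative
combination of $f$ and $f'$.
\item If $W$ contains $0$ and the spectrum of $g$, then
$\{\Lambda+W:\Lambda\in\cF\}$ certifies $g^2f$.
\item If $L:\F_2^{m'}\to\F_2^m$ is linear, then
$\{L^{\top}\Lambda:\Lambda\in\cF\}$ certifies $z\mapsto f(Lz\oplus s)$ for
every $s\in\F_2^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g$ has spectrum in $\Lambda$, then $y(g^2)=\hat g^{\top}M_\Lambda(y)\hat g$.
This proves the first part. The second is immediate, the third follows from
$\chi_\alpha\chi_\beta=\chi_{\alpha+\beta}$, and the fourth from
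$\chi_\alpha(Lz\oplus s)=\chi_\alpha(s)\chi_{L^{\top}\alpha}(z)$.
\end{proof}

The frame in the last part does not depend on $s$. This is how a small program
will enforce exponentially many inequalities.

\section{Lower bound for the Lasserre hierarchy for $\Knapsack$}\label{sec:lower}

We first record why one has to leave the Lasserre hierarchy. This is a direct
consequence of a theorem of Grigoriev, and is not used later. Level $t$ of the
hierarchy, as defined in~\cite{KMN}, has variables $y_I\in[0,1]$ for
$I\subseteq[n]$ with $|I|\le2t$. It requires $y_\emptyset=1$,
\[
(y_{I\cup J})_{|I|,|J|\le t}\succeq0\qquad\text{and}\qquad
\Bigl(Cy_{I\cup J}-\sum_ic_iy_{I\cup J\cup\{i\}}\Bigr)_{|I|,|J|\le t-1}\succeq0 .
\]

\begin{proposition}
For $n\ge3t$, the worst-case integrality gap of level $t$ is at least
$1+1/(2t-1)$.
\end{proposition}

\begin{proof}
Take unit sizes and values, $2t-1<C<2t$, and
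$y_I=\prod_{i=0}^{|I|-1}\frac{C-i}{n-i}\in[0,1]$. Grigoriev~\cite{Gri} proved
that for this $y$ the first matrix is positive semidefinite whenever
$t-1<C<n-t+1$. The second matrix is zero, because
$(n-|I|)y_{I\cup\{i\}}=(C-|I|)y_I$ for $i\notin I$. The value of $y$ is $C$ and
the optimum is $2t-1$. Now let $C$ tend to $2t$.
\end{proof}

\section{A decomposition theorem for sparse moment matrices}\label{sec:decomp}

In this section we show that, for a suitable frame, every vector of the moment
cone behaves like a nonnegative combination of points when it is tested against
thresholds. The frame comes from an approximation to the indicator of $z=0$.

\begin{definition}[zero test]\label{def:test}
A \emph{zero test with error $\delta$} on $\F_2^m$ is a pair $(h,\cF)$, where
$h:\F_2^m\to\R$ satisfies $h(0)=1$ and the frame $\cF$ certifies
\[
h,\qquad 1-h,\qquad\text{and}\qquad z_j(\delta-h)\quad(j=1,\dots,m).
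\]
The test has size $\size(\cF)$, and it is \emph{linear} if $\cF$ is.
\end{definition}

Fix such a test. Let $\pi_j$ be the linear map that keeps the first $j$
coordinates and sets the others to zero. Define
\begin{equation}\label{eq:star}
\cF^*=\bigl\{\pi_j\Lambda+\{0,e_k\}:\ \Lambda\in\cF,\ 0\le j\le m,\ 1\le k\le m\bigr\}.
\end{equation}
Then $\size(\cF^*)\le2m(m+1)\size(\cF)$, and $\cF^*$ is linear if $\cF$ is. We
identify $b\in\F_2^m$ with the integer $\sum_jb_j2^{m-j}$, so $b_1$ is the most
significant bit.

\begin{theorem}\label{thm:decomp}
There are linear functionals $\ell_1,\dots,\ell_{2^m-1}$ such that for every
$y\in\cK(\cF^*)$ there is a nonnegative measure $\mu$ on $\F_2^m$ with the
following properties:
\begin{enumerate}
\item the total mass of $\mu$ is $y_0$;
\item if $y_{e_j}=(-1)^\beta y_0$, where $\beta\in\{0,1\}$, then $b_j=\beta$ on
the support of $\mu$; and
\item for all $s\in\F_2^m$ and $1\le\theta<2^m$,
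\[
\bigl|\,\ell_\theta(\tau_sy)-\mu\{b:\ b\oplus s\ge\theta\}\,\bigr|\le m^2\delta\,y_0 .
\]
\end{enumerate}
\end{theorem}

For a binary string $\omega$ of length $j\le m$, let $[\omega]$ be the set of
points with prefix $\omega$. In place of the indicator of $[\omega]$ we use
\[
h_\omega(b)=h\bigl(\pi_j(b\oplus\omega)\bigr),
\]
where $\omega$ is padded with zeros. For the empty string this is the constant
$h(0)=1$. The next lemma says that the numbers $y(h_\omega)$ are almost
additive.

\begin{lemma}\label{lem:additive}
Let $y\in\cK(\cF^*)$, let $\omega$ have length $j-1<m$, and let
$\beta\in\{0,1\}$. Write $I_\beta=\one[b_j=\beta]$, and put
$q(\omega\beta)=y(h_\omega I_\beta)$. Then
\begin{gather*}
q(\omega0)+q(\omega1)=y(h_\omega),\qquad 0\le q(\omega\beta)\le y(I_\beta),\\
0\le y(h_{\omega\beta})-q(\omega\beta)\le\delta y_0 .
\end{gather*}
\end{lemma}

\begin{proof}
The equality follows from $I_0+I_1=1$. The function $I_\beta=I_\beta^2$ has
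spectrum $\{0,e_j\}$. By Lemma~\ref{lem:rules}, $\cF^*$ therefore certifies
$h_\omega I_\beta$ and $(1-h_\omega)I_\beta$. This gives
$0\le q(\omega\beta)\le y(I_\beta)$. In particular $y(I_0)$ and $y(I_1)$ are
nonnegative, and their sum is $y_0$.

The functions $h_{\omega\beta}$ and $h_\omega$ agree where $b_j=\beta$. Hence
\[
y(h_{\omega\beta})-q(\omega\beta)=y(h_{\omega\beta}I_{1-\beta}),
\]
and the right side is nonnegative as before. Substituting
$z=\pi_j(b\oplus\omega\beta)$ in $z_j(\delta-h(z))$ shows that $\cF^*$ certifies
$I_{1-\beta}(\delta-h_{\omega\beta})$. So the right side is at most
$\delta y(I_{1-\beta})\le\delta y_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
We define $\mu[\omega]\ge0$ by induction on the length of $\omega$, maintaining
\begin{equation}\label{eq:prefix}
0\le y(h_\omega)-\mu[\omega]\le|\omega|\,\delta y_0 .
\end{equation}
The whole space receives mass $y_0$. Given $\mu[\omega]$, put
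\[
\mu[\omega\beta]=\frac{\mu[\omega]}{y(h_\omega)}\,q(\omega\beta),
\]
and put $\mu[\omega\beta]=0$ if $y(h_\omega)=0$. In the latter case
$\mu[\omega]=0$ by~\eqref{eq:prefix}, so in both cases
$\mu[\omega0]+\mu[\omega1]=\mu[\omega]$. The two numbers
$q(\omega\beta)-\mu[\omega\beta]$ are nonnegative and add up to
$y(h_\omega)-\mu[\omega]$. Adding the last inequality of
Lemma~\ref{lem:additive} proves~\eqref{eq:prefix} for $\omega\beta$. We have
defined a measure with the first property.

If $y_{e_j}=(-1)^\beta y_0$, then $y(\one[b_j\ne\beta])=0$. By
Lemma~\ref{lem:additive}, $q$ vanishes on all strings of length $j$ that end in
$1-\beta$, and then so does $\mu$. This is the second property.

For $1\le\theta<2^m$, split the set $\{b:b>\theta-1\}$ according to the first
bit in which $b$ differs from $\theta-1$. This writes it as a disjoint union of
sets $[\omega]$, $\omega\in\Omega_\theta$, with $|\Omega_\theta|\le m$. Define
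\[
\ell_\theta(y)=\sum_{\omega\in\Omega_\theta}y(h_\omega).
\]
Given $s$ and $\omega$, let $\omega'$ be the bitwise sum of $\omega$ and the
prefix of $s$ of the same length. Then $(\tau_sy)(h_\omega)=y(h_{\omega'})$ and
$\{b:b\oplus s\in[\omega]\}=[\omega']$. Summing~\eqref{eq:prefix} over these
strings $\omega'$ gives the third property.
\end{proof}

\section{A zero test of polynomial size}\label{sec:test}

It remains to supply small zero tests.

\begin{theorem}\label{thm:test}
Let $m\ge2$ and $0<\delta\le1/2$. On $\F_2^m$ there are
\begin{enumerate}
\item a zero test with error $\delta$ and size $(m/\delta)^{O(1)}$, and
\item a linear zero test with error $\delta$ and size $(m/\delta)^{O(\log m)}$.
\end{enumerate}
The frames can be listed in time polynomial in these bounds.
\end{theorem}

We prove the first part here, and the second in Appendix~\ref{app:linear}. In
both we may increase $m$, since by Lemma~\ref{lem:rules} setting the extra
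coordinates to zero turns a test into a test that is no larger.

For a multiset $S$ of vectors in $\F_2^m$, let $d_S(z)$ be the fraction of
$\alpha\in S$ with $\alpha\cdot z=1$. This is the relative weight of the
encoding of $z$ in the linear code defined by $S$.

\begin{definition}[certified distance]
A frame \emph{certifies distance $\kappa$ for $S$} if it certifies
$d_S-\kappa z_j$ for every $j$.
\end{definition}

We alternate two operations. The first squares the dimension and loses
distance. The second restores the distance while multiplying $|S|$ by only a
constant.

\begin{lemma}[tensoring]\label{lem:tensor}
Suppose that $\cF$ certifies distance $\kappa$ for $S$. Let $T$ be the multiset
of the $|S|^2$ matrices $\alpha\beta^{\top}\in\F_2^{m\times m}$ with
$\alpha,\beta\in S$. Then a frame of size at most $(|S|+1)\size(\cF)$ certifies
distance $\kappa^2$ for $T$.
\end{lemma}

\begin{proof}
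For a matrix $Z$ we have $d_T(Z)=\avg_{\beta\in S}d_S(Z\beta)$ and
$\avg_{\beta\in S}(Z\beta)_i=d_S(Z^{\top}e_i)$. Therefore
\[
d_T(Z)-\kappa^2Z_{ij}
=\avg_{\beta\in S}\bigl(d_S(Z\beta)-\kappa(Z\beta)_i\bigr)
+\kappa\bigl(d_S(Z^{\top}e_i)-\kappa(Z^{\top}e_i)_j\bigr).
\]
Each bracket is a certified function composed with a linear map. By
Lemma~\ref{lem:rules}, one copy of $\cF$ is needed for each of the $|S|$ maps
$Z\mapsto Z\beta$, and one for the map $Z\mapsto Z^{\top}e_i$. This is the
stated bound for the entries of a fixed row $i$, and the lemma is to be read
row by row. Taking the union over the rows, a single frame of size at most
\begin{equation}\label{eq:tensor}
(|S|+m)\size(\cF)
\end{equation}
serves for all entries. Only the bound~\eqref{eq:tensor} is used below.
\end{proof}

For the second operation we use the Margulis--Gabber--Galil expanders
\cite[Theorem~8.2]{HLW}. For every $r$, these are explicit $8$-regular
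multigraphs on $r^2$ vertices whose transition matrices are symmetric and have
norm at most $5\sqrt2/8<1$ on the vectors of mean zero. Taking a fixed power
gives graphs of constant degree $D$ for which this norm is at most
$\lambda=1/50$.

\begin{lemma}[amplification]\label{lem:amplify}
Suppose that $\cF$ certifies distance $1/16$ for a multiset $T$ in $\F_2^m$, and
that $|T|$ is a square. For every $0<\delta\le1/2$ there are a multiset $S$ and
a frame $\cF'$ with
\[
|S|\le|T|\,\delta^{-O(1)},\qquad\size(\cF')\le4m|S|^2\size(\cF),
\]
such that $(1-2d_S,\cF')$ is a zero test with error $\delta$. Moreover, $\cF'$
certifies distance $(1-\delta)/2$ for $S$.
\end{lemma}

\begin{proof}
Put the expander on the vertex set $T$. Let $\rho=\frac{30}{31}+32\lambda^2<1$,
and let $k\ge1$ be the least integer with $\rho^k\le\delta$. For every walk
$\alpha_1,\dots,\alpha_{2k-1}$, put all its $2^{2k-1}$ subset sums into $S$.
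Then $|S|=|T|D^{2k-2}2^{2k-1}\le|T|\delta^{-O(1)}$. Writing
$u_\alpha=(1+\chi_\alpha)/2=\one[\alpha\cdot z=0]$, we have
\[
h:=1-2d_S=\avg_{\alpha\in S}\chi_\alpha
=\avg_{\text{walks}}\ \prod_{i=1}^{2k-1}u_{\alpha_i},
\]
and $h(0)=1$. Let $W$ be the set underlying $S$. It contains $0$, the elements
of $T$, and the subset sums of all shorter walks. Let $W_j=W+\{0,e_j\}$ and
\[
\cF'=\{W+W_j:1\le j\le m\}\ \cup\ \{\Lambda+W_j:\Lambda\in\cF,\ 1\le j\le m\}.
\]
This frame satisfies the size bound. It certifies $h$, $1-h$, $z_j$ and
$(1-z_j)(1-h)$, since each is an average of $0/1$-valued functions with spectrum
in $W_j$.

Fix $j$. To certify $z_j(\delta-h)$ we write the spectral analysis of the walk
as a sum of squares. Give $\R^T$ the inner product
$\langle f,g\rangle=\avg_\alpha f_\alpha g_\alpha$, and let $\one$ be the
all-ones vector. Write the transition matrix as $A=J+E$, where
$Jf=\langle\one,f\rangle\one$. Then $E$ is symmetric and $\|E\|\le\lambda$. Let
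$U$ be the diagonal matrix with entries $u_\alpha$. It depends on $z$, it is an
orthogonal projection, and $\|U\one\|^2=1-d_T$. Define
\[
f_0=z_j\one,\qquad f_{i+1}=UAf_i\quad(0\le i<k).
\]
Each entry of $f_i$ is $z_j$ times an average of products of $u_\alpha$ along
walks with $i$ vertices, so its spectrum lies in $W_j$. Also $\|f_0\|^2=z_j$ and
$\|f_k\|^2=z_j\langle\one,U(AU)^{2k-2}\one\rangle=z_jh$. Hence
\begin{equation}\label{eq:telescope}
z_j(\delta-h)=(\delta-\rho^k)z_j
+\sum_{i=0}^{k-1}\rho^{k-1-i}\bigl(\rho\|f_i\|^2-\|f_{i+1}\|^2\bigr).
\end{equation}

Let $f=f_i$, $\bar f=\langle\one,f\rangle$ and $g=Ef$, so that
$Af=\bar f\one+g$. We claim that
\begin{equation}\label{eq:sos}
\begin{split}
\rho\|f\|^2-\|UAf\|^2={}&\tfrac1{31}\|U(\bar f\one-31g)\|^2+32\|(I-U)g\|^2
+32\langle f,(\lambda^2I-E^2)f\rangle\\
&+\tfrac{30}{31}\|f-\bar f\one\|^2
+\tfrac{32}{31}\bar f^{\,2}\bigl(d_T-\tfrac1{16}z_j\bigr).
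\end{split}
\end{equation}
Indeed, the cross terms cancel in
\[
\|UAf\|^2+\tfrac1{31}\|U(\bar f\one-31g)\|^2
=32\|Ug\|^2+\tfrac{32}{31}\bar f^{\,2}(1-d_T).
\]
Adding the second and third terms on the right of~\eqref{eq:sos} to
$32\|Ug\|^2$ gives $32\lambda^2\|f\|^2$. Since $\bar fz_j=\bar f$, adding the
fourth and fifth terms to $\frac{32}{31}\bar f^{\,2}(1-d_T)$ gives
$\frac{30}{31}\|f\|^2$. This proves the claim.

The matrix $\lambda^2I-E^2$ is positive semidefinite and does not depend on $z$.
So the first four terms on the right of~\eqref{eq:sos} are sums of squares of
functions with spectrum in $W+W_j$. The fifth is certified by
$\{\Lambda+W_j:\Lambda\in\cF\}$, by the hypothesis and Lemma~\ref{lem:rules}.
By~\eqref{eq:telescope}, $\cF'$ certifies $z_j(\delta-h)$. The last assertion
follows from
\[
2d_S-(1-\delta)z_j=(1-z_j)(1-h)+z_j(\delta-h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:test}]
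Let $m_i=2^{2^i}$. We construct multisets $S_i$ in $\F_2^{m_i}$, and frames
$\cF_i$ that certify distance $1/4$ for them. Start with $S_0=\{e_1,e_2\}$ and
$\cF_0=\{\F_2^2\}$. This frame certifies every nonnegative function, in
particular $(z_1+z_2)/2-z_j/4$. To pass from $i$ to $i+1$, tensor and then apply
Lemma~\ref{lem:amplify} with error $1/2$.

There is an absolute constant $\gamma\ge1$ with $|S_{i+1}|\le\gamma|S_i|^2$.
Thus $\gamma|S_i|\le(2\gamma)^{2^i}=m_i^{O(1)}$. By~\eqref{eq:tensor} and
Lemma~\ref{lem:amplify},
\[
\size(\cF_{i+1})\le4m_{i+1}|S_{i+1}|^2(|S_i|+m_i)\size(\cF_i)
\le m_{i+1}^{O(1)}\size(\cF_i).
\]
Since $m_0m_1\cdots m_i\le m_i^2$, it follows that $\size(\cF_i)=m_i^{O(1)}$.

Stop at the first $i\ge1$ with $m_i\ge m$, so that $m_i\le m^2$. In the last
amplification use error $\delta$ in place of $1/2$. This costs a further factor
$\delta^{-O(1)}$ and gives the test. Every step lists its sets explicitly, in
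time polynomial in the stated bounds.
\end{proof}

\section{Upper bounds for $\Knapsack$}\label{sec:upper}

We now combine Theorems~\ref{thm:decomp} and~\ref{thm:test}. Think of an $m$-bit
counter that starts at $b^0=2^m-1-C$ and is increased by $c_i$ when object $i$
is selected. A set of objects is feasible exactly when the counter does not
overflow.

We describe this process by an acyclic network. Each arc $a$ has a
\emph{weight} $\wt(a)$, a \emph{mask} $s_a\in\F_2^m$, and a \emph{guard}, which
is a list of conditions of the form $b_j=\beta$. The main nodes are
$0,1,\dots,n$, with source $0$ and sink $n$. There are two routes from $i-1$ to
$i$. One is a single arc, which skips object $i$. The other consists of an arc
$a_i$, which selects object $i$, followed by one \emph{stage} for each power of
two in the binary expansion of $c_i$. The skipping and selecting arcs have
weight $0$, mask $0$ and an empty guard. The stage for $2^{m-k}$ consists of $k$
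parallel arcs of weight $2^{m-k}$. The $j$-th of them has
\[
\text{guard}\quad b_j=0,\ \ b_{j+1}=\dots=b_k=1,\qquad\qquad
\text{mask}\quad e_j+\dots+e_k .
\]
The network has $O(nm^2)$ arcs, and every path has at most $n(m+1)$ arcs. The
weight of a path from the source to the sink is the total size of the objects it
selects.

\begin{lemma}\label{lem:counter}
If $b$ satisfies the guard of $a$, then $b\oplus s_a=b+\wt(a)$ as integers. If
$b+2^{m-k}<2^m$, then $b$ satisfies the guard of some arc in the stage for
$2^{m-k}$.
\end{lemma}

\begin{proof}
The first assertion is trivial for arcs of weight $0$. For the others it is the
identity $2^{m-j}-\sum_{l=j+1}^k2^{m-l}=2^{m-k}$. In the second, the bits
$b_1,\dots,b_k$ cannot all be $1$, and we take the last $j\le k$ with $b_j=0$.
\end{proof}

\begin{definition}[the relaxation]\label{def:Q}
Let $(h,\cF)$ be a zero test on $\F_2^m$, and let $\cF^*$ be as
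in~\eqref{eq:star}. The set $Q$ consists of the points $x\in\R^n$ for which
there are vectors $y^a\in\cK(\cF^*)$, one for each arc, such that
\begin{align}
y^a_{e_j}&=(-1)^\beta y^a_0
&&\text{for each condition $b_j=\beta$ in the guard of $a$},\label{eq:guard}\\
\sum_{a\text{ leaving }0}y^a&=\chi(b^0),\label{eq:source}\\
\sum_{a\text{ leaving }w}y^a&=\sum_{a\text{ entering }w}\tau_{s_a}y^a
&&\text{for each node $w$ other than $0$ and $n$},\label{eq:flow}\\
x_i&=y^{a_i}_0&&\text{for }i=1,\dots,n.\notag
\end{align}
\end{definition}

\begin{theorem}\label{thm:main}
For every $\Knapsack$ polytope $P\subseteq\R^n$ and every $0<\eta\le1$, there is
an SDP relaxation $Q$ of size $(n/\eta)^{O(1)}$ such that
$P\subseteq Q\subseteq[0,1]^n$ and
\[
\max_{x\in Q}v\cdot x\le\OPT(v)+\eta\|v\|_1\qquad\text{for all }v\in\R^n .
\]
There is also an LP relaxation of size $(n/\eta)^{O(\log n)}$ with the same
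properties. Each can be constructed in time polynomial in its size bound and
the input length.
\end{theorem}

\begin{proof}
Use Definition~\ref{def:Q} with one of the two tests of Theorem~\ref{thm:test}
and $\delta=\eta/(5nm^3)$. The program has size polynomial in $n$, $m$ and
$\size(\cF)$, and it is an LP if the test is linear. Since $m=O(n^3)$, the bounds
on size and time follow.

Given a feasible set of objects, run the counter. By Lemma~\ref{lem:counter} it
follows a path on which all guards are satisfied. Put $y^a=\chi(b)$ if the
counter enters arc $a$ with value $b$, and $y^a=0$ for arcs off the path. All
constraints hold, so $P\subseteq Q$ by convexity.

Now let $x\in Q$, with vectors $y^a$. The numbers $y^a_0$ are nonnegative, and
translation does not change them. By~\eqref{eq:source} and~\eqref{eq:flow} they
form a unit flow from the source to the sink. Hence $x\in[0,1]^n$ and
\begin{equation}\label{eq:mass}
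\sum_ay^a_0\le n(m+1).
\end{equation}

Fix $v$ and let $B=\|v\|_1$. Put $\val(a_i)=v_i$, and $\val(a)=0$ for all other
arcs. For a node $w$ and an integer $0\le b<2^m$, define
\[
F_w(b)=\max_R\Bigl(\val(R)-B\cdot\one[\,b+\wt(R)\ge2^m\,]\Bigr),
\]
where $R$ ranges over all paths from $w$ to the sink, with guards ignored. Then
$F_n=0$. Also $F_0(b^0)=\OPT(v)$, because an infeasible set contributes at most
$0\le\OPT(v)$. If $a$ goes from $w$ to $w'$ and $b$ satisfies its guard, then
Lemma~\ref{lem:counter} gives
\begin{equation}\label{eq:bellman}
F_w(b)\ge\val(a)+F_{w'}(b\oplus s_a).
\end{equation}

Each $F_w$ is nonincreasing and decreases by at most $B$ in total. So we can
write
\[
F_w(b)=F_w(0)-\sum_{\theta=1}^{2^m-1}\Delta_{w,\theta}\,\one[b\ge\theta],
\qquad\Delta_{w,\theta}\ge0,\qquad\sum_\theta\Delta_{w,\theta}\le B .
\]
Define the linear functional
$\Phi_w(y)=F_w(0)y_0-\sum_\theta\Delta_{w,\theta}\ell_\theta(y)$. If $\mu$ is the
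measure that Theorem~\ref{thm:decomp} assigns to $y\in\cK(\cF^*)$, its first and
third properties give, for every $s$,
\begin{equation}\label{eq:approx}
\Bigl|\Phi_w(\tau_sy)-\int F_w(b\oplus s)\,d\mu(b)\Bigr|\le Bm^2\delta\,y_0 .
\end{equation}

Consider an arc $a$ from $w$ to $w'$. By~\eqref{eq:guard} and the second
property, the measure assigned to $y^a$ is supported on points that satisfy the
guard of $a$. Integrate~\eqref{eq:bellman} against it, and
apply~\eqref{eq:approx} once with $s=0$ and once with $s=s_a$. We get
\[
\val(a)\,y^a_0\le\Phi_w(y^a)-\Phi_{w'}(\tau_{s_a}y^a)+2Bm^2\delta\,y^a_0 .
\]
Sum this over all arcs. The functionals are linear, so by~\eqref{eq:flow} the
terms at every node other than the source and the sink cancel. At the sink
$\Phi_n=0$. Using~\eqref{eq:source} and~\eqref{eq:mass},
\[
v\cdot x\le\Phi_0(\chi(b^0))+2n(m+1)Bm^2\delta .
\]
By the first two properties, the measure assigned to $\chi(b^0)$ is the unit
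mass at $b^0$. So~\eqref{eq:approx} gives
$\Phi_0(\chi(b^0))\le\OPT(v)+Bm^2\delta$. Altogether,
$v\cdot x\le\OPT(v)+5nm^3\delta B=\OPT(v)+\eta B$.
\end{proof}

The multiplicative statements of the introduction now follow. In the first we
make the usual assumption that every object fits by itself. Otherwise, set
$x_i=0$ for the objects that do not.

\begin{corollary}\label{cor:max}
Let $0<\epsilon\le1$ and $c_i\le C$ for all $i$. Then $P$ has an SDP relaxation
of size $(n/\epsilon)^{O(1)}$ and an LP relaxation of size
$(n/\epsilon)^{O(\log n)}$, each with integrality gap at most $1+\epsilon$.
\end{corollary}

\begin{proof}
Take $\eta=\epsilon/n$. Replacing the negative entries of $v$ by zero does not
change $\OPT(v)$, and does not decrease $v\cdot x$ for $x\in Q$. For $v\ge0$ we
have $\|v\|_1\le n\,\OPT(v)$.
\end{proof}

In $\MinKnapsack$ we are given a demand $C'\le\sum_ic_i$, and minimize a
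nonnegative cost over
$P'=\mathrm{conv}\{x\in\{0,1\}^n:c\cdot x\ge C'\}$.

\begin{corollary}\label{cor:min}
Let $0<\epsilon\le1$. Then $P'$ has an SDP relaxation of size
$(n/\epsilon)^{O(1)}$ and an LP relaxation of size $(n/\epsilon)^{O(\log n)}$.
Each of these relaxations $Q'$ satisfies
\[
\min_{x\in P'}v\cdot x\le(1+\epsilon)\min_{x\in Q'}v\cdot x
\qquad\text{for all }v\ge0 .
\]
\end{corollary}

\begin{proof}
We have $P'=\one-P$ for the capacity $C=\sum_ic_i-C'$. Let $Q'=\one-Q$, with
$\eta=\epsilon/(2n)$. Fix $v\ge0$, let $\nu$ be its minimum over $P'$, and put
$v'_i=\min(v_i,\nu)$. The minimum of $v'$ over $P'$ is still $\nu$, since any
solution whose cost has changed contains an object of new cost $\nu$. For
$x\in Q'$, Theorem~\ref{thm:main} gives
\[
v\cdot x\ge v'\cdot x\ge\nu-\eta\|v'\|_1\ge(1-\epsilon/2)\nu\ge\frac{\nu}{1+\epsilon}.
\qedhere
\]
\end{proof}

\section{Conclusion}

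The Lasserre hierarchy needs $\Theta(1/\epsilon)$ levels to approximate
$\Knapsack$ within $1+\epsilon$. Moment matrices indexed by a few well-chosen
parities of the running total achieve the same gap in size polynomial in $n$ and
$1/\epsilon$. The exponent of our polynomial is large, and we have not tried to
reduce it.

For linear programs, the question of Van Vyve and Wolsey remains open, although
any lower bound can now be at most quasi-polynomial in $n/\epsilon$. Our proof
needs a non-polyhedral constraint in only one place, the expander
inequality~\eqref{eq:sos}. A linear zero test of size $(m/\delta)^{O(1)}$ would
give a positive answer, with no change to Sections~\ref{sec:decomp}
and~\ref{sec:upper}. We do not know whether such a test exists.

\section*{Appendix}
\appendix

\section{A linear zero test}\label{app:linear}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:test}]
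A nonnegative function that depends only on the parities
$\alpha_1\cdot z,\dots,\alpha_k\cdot z$ is certified by the span of
$\alpha_1,\dots,\alpha_k$, because its square root has spectrum in that
subspace. All our certificates are sums of such functions.

We may assume that $m=2^d$. Let $r$ be the least integer with $2^r\ge d/\delta$.
Place $z_1,\dots,z_m$, viewed in the field $\F_{2^r}$, at the leaves of a
complete binary tree of height $d$. Given $t=(t_1,\dots,t_d)\in\F_{2^r}^d$,
label each node at height $l\ge1$ by
\[
(\text{label of its left child})+t_l\cdot(\text{label of its right child}).
\]
For fixed $t$, every label is an $\F_2$-linear function of $z$, so it is
determined by $r$ parities. Let $h(z)$ be the fraction of $t$ for which the root
has label zero. Then $h(0)=1$, and both $h$ and $1-h$ are averages of $2^{rd}$
nonnegative functions of $r$ parities.

Fix a leaf $j$. Let $N_l$ be the indicator that its ancestor at height $l$ has
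label zero. It depends on $z$ and $t_1,\dots,t_l$, and $N_0=1-z_j$. For fixed
$t_1,\dots,t_{l-1}$, consider the function
\begin{equation}\label{eq:level}
z_j\Bigl(N_{l-1}+2^{-r}-\avg_{t_l}N_l\Bigr).
\end{equation}
It is nonnegative. This is clear if $N_{l-1}=1$. Otherwise the two children of
the ancestor at height $l$ do not both have label zero, so at most one value of
$t_l$ gives $N_l=1$. Furthermore, \eqref{eq:level} depends only on $z_j$ and the
labels of these two children, that is, on at most $2r+1$ parities.

Average~\eqref{eq:level} over $t_1,\dots,t_{l-1}$ and sum over $l=1,\dots,d$.
Since $z_jN_0=0$, the result is $z_j(d2^{-r}-h)$. Adding the nonnegative
function $(\delta-d2^{-r})z_j$ gives $z_j(\delta-h)$.

In total we have used $O(md\,2^{rd})$ explicit subspaces, each with at most
$2^{2r+1}$ elements. As $2^r\le2d/\delta$, they form a linear frame of size
$(m/\delta)^{O(\log m)}$.
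\end{proof}

\end{document}
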